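\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Self-avoiding walk on high-dimensional tori]{The scaling window and the dense regime for self-avoiding walk on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the number of $n$-step walks on a discrete torus of volume $V$, for the strictly self-avoiding nearest-neighbour model in every dimension $d\ge5$. The size of $n^2/V$ separates a dilute, a critical and a dense regime.

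In the critical regime, we prove that the ratio of this number to its counterpart on $\Z^d$ is $\exp(-\alpha n^2/2V)+o(1)$, where $\alpha$ is determined by the intersections of two infinite self-avoiding walks. This establishes the scaling window of width $V^{-1/2}$ at the critical point, with its conjectured universal profile. In the dense regime, we prove that the same ratio is $\exp(-\Theta(n^2/V))$, up to a positive density of occupied sites. As applications, we find the limit law of the length of the critical walk, and we show that the density and the free energy of the supercritical walk vanish like $z-z_c$ and $(z-z_c)^2$, both on the torus and in a box.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and related literature}
We study self-avoiding walk in a finite volume above its upper critical dimension. The standard reference for the model is Madras and Slade~\cite{MS}. On $\Z^d$ with $d\ge5$, Hara and Slade~\cite{HS1,HS2} used the lace expansion of Brydges and Spencer~\cite{BS} to prove that the number $c_n$ of $n$-step walks is asymptotic to $A\mu^n$. On a torus with $V$ sites this cannot hold for all $n$, since no walk has $V$ steps. The problem is to find the length at which the torus changes the count, and to describe the change.

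On the complete graph this is the birthday problem. The relevant length is $V^{1/2}$, and the susceptibility has an explicit profile in a window of width $V^{-1/2}$; see Deng et al.~\cite{DGGNZ} and Slade~\cite{SladeK}. The same profile is conjectured for tori of dimension $d>4$. It is the zero-component case of the conjectures of Michta, Park and Slade~\cite{MPS}, which have their origin in~\cite{BZ}; see also~\cite[Section~1.3]{LPS}.

The rigorous results on the torus approach the window from below. Slade~\cite{SladeP} proved a plateau for the two-point function of weakly self-avoiding walk, and Liu~\cite{Liu} extended it to the strict model. These results give a lower bound of order $V^{1/2}$ on the critical susceptibility. For weak repulsion, Michta and Slade~\cite{MiS} proved that the partition function keeps its $\Z^d$ asymptotics while $n=o(V^{1/2})$. They conjectured that it changes at $n\asymp V^{1/2}$, and left the existence of the scaling window as an open problem. In this article we solve that problem for the strict model, and we identify the profile.

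Less is known above the critical point $z_c=1/\mu$. Madras~\cite{Madras} located the phase transition for walks crossing a box. Duminil-Copin, Kozma and Yadin~\cite{DKY} proved that supercritical walks are space-filling, and Yadin~\cite{Yadin} treated finite graphs of large girth. To our knowledge, the rate at which the density vanishes as $z\downarrow z_c$ had not been determined on $\Z^d$ for any $d\ge2$. We determine it, up to constants, for $d\ge5$.

The telescoping step in Section~\ref{sec:critical} resembles an argument of Ganguly and Xiang~\cite{GX}. They approximate a mean-field particle system on its critical time scale by evaluating a solution of the limiting backward equation along the finite system. Only a one-step discrepancy of generators then has to be estimated. For long times they use an exponential moment bound. Self-avoiding walk is neither Markov nor mean-field, but we show that finitely many long pieces of the walk can be shifted independently at a vanishing cost in total variation (Lemma~\ref{lem:shift}). On the torus, the shifted pieces form a mean-field chain.

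Several ideas are borrowed. The identity used to cut the walk is the one behind its convergence to Brownian motion~\cite[Lemma~5.2.5]{MS}. Peres and Revelle~\cite{PR} reduced loop-erased walk on the torus to a birthday problem for its segments. The infinite self-avoiding walk was constructed in~\cite{Lawler,HS1}, and a two-sided version was studied by Markering~\cite{Markering}. For simple random walks, the volume of the Minkowski sum of two ranges was studied in~\cite{AOSS}.

\subsection{Main results: scaling regimes and bounds}
Let $c_n^\T$ count the $n$-step self-avoiding walks from the origin on the torus. A walk has about $n^2/2$ pairs of times, and two distant times give the same site of the torus with probability of order $1/V$. We therefore take $\theta=n^2/V$ as the scaling parameter. We call the cases $\theta\to0$, $\theta\asymp1$ and $\theta\to\infty$ the dilute, critical and dense regimes.

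Theorem~\ref{thm:window} shows that $c_n^\T/c_n=e^{-\alpha\theta/2}+o(1)$, uniformly in $n$. The constant $\alpha\in(0,1]$ accounts for the fact that intersections come in clusters. Theorem~\ref{thm:dense} bounds $c_n^\T/c_n$ between $e^{-C\theta}$ and $Ce^{-c\theta}$ for all $n$ up to a fixed fraction of $V$. It also covers walks confined to a box.

\subsection{Applications of the main theorems}
At fugacity $z_ce^{w/\sqrt V}$, the susceptibility is asymptotic to $A\sqrt V\int_0^\infty e^{wt-\alpha t^2/2}\,dt$ for every real $w$. At $z_c$, the rescaled length of the walk converges to a half-normal law. At fugacity $z_ce^{\varepsilon}$ with $\varepsilon\ge0$ small, the mean length is of order $\sqrt V+\varepsilon V$.

\subsection{Organization of the paper}
The inputs and the theorems are in Section~\ref{sec:framework}. Sections~\ref{sec:critical} and~\ref{sec:dense} treat the critical and the dense regime, and Section~\ref{sec:app} contains the applications. The lemmas that use the lace expansion are proved in Appendix~\ref{app:reg}. Appendix~\ref{app:aux} collects estimates on Green functions.

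\textbf{Notations:} For $x\in\Z^d$, $|x|$ is the supremum norm and $\jb x=1\vee|x|$. For sets, $|Y|$ is the cardinality and $Y-Y'=\{y-y':y\in Y,\,y'\in Y'\}$. We identify a walk with its range when convenient. We write $x\equiv y$ if $x-y\in L\Z^d$, and we call a set \emph{periodic} if it is invariant under $L\Z^d$. Positive constants $c,C$ depend only on $d$ and may change from line to line.

\section{Framework and main results}\label{sec:framework}
The dimension $d\ge5$ is fixed throughout.

\subsection{The walk and its infinite-volume characteristics}
Let $c_n(x)$ be the number of $n$-step nearest-neighbour self-avoiding walks on $\Z^d$ from $0$ to $x$, and let $c_n=\sum_xc_n(x)$. Let $\PP_n$ be the uniform law on these $c_n$ walks. Put $\mu=\lim c_n^{1/n}$, $z_c=1/\mu$ and $G_z(x)=\sum_nc_n(x)z^n$. Submultiplicativity gives $c_nz_c^n\ge1$.

For a nearest-neighbour walk $\eta$ with $|\eta|=j\ge1$ steps, define
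\[
J(\eta)=\sum_\Gamma\prod_{(s,t)\in\Gamma}\bigl(-\one\{\eta_s=\eta_t\}\bigr).
\]
The sum is over all sets $\Gamma$ of integer pairs $0\le s<t\le j$ such that the open intervals $(s,t)$ cover $(0,j)$. We put $J(\eta)=1$ if $|\eta|=0$. We use the following known results.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item[(i)] $c_nz_c^n\to A\in[1,\infty)$. In particular, $A_*:=\sup_nc_nz_c^n<\infty$.
\item[(ii)] Under $\PP_n$, the path $(n^{-1/2}\omega_{\lfloor nt\rfloor})_{t\le1}$ converges in law to a nondegenerate Brownian motion. For each $r$, the law of the first $r$ steps converges.
\item[(iii)] $|\widehat G_z(p)|\le C|p|^{-2}$ for $0<z<z_c$ and $p\in[-\pi,\pi]^d$.
\item[(iv)] $\sum_\eta|\eta|\,|J(\eta)|\,z_c^{|\eta|}<\infty$, where $\eta$ ranges over walks from $0$.
\item[(v)] There is $c_0>0$ such that, for $N\ge1$ and $z=z_ce^{-1/N}$,
\[
G_z(x)\le Cg_N(x),\qquad\text{where}\quad g_N(x):=\jb x^{2-d}e^{-c_0|x|/\sqrt N}.
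\]
\end{enumerate}
\end{proposition}

Parts (i)--(iv) are due to Hara and Slade~\cite{HS1,HS2}. Part (iv) is the absolute convergence of the differentiated lace expansion at $z_c$. Part (v) is Liu's bound~\cite{Liu}, which builds on~\cite{Hara}, combined with the fact from~\cite{HS1} that the correlation length is of order $(z_c-z)^{-1/2}$.

Cut a walk with law $\PP_n$ at fixed times into $q$ pieces of lengths $n_1,\dots,n_q$, and translate each piece to the origin. Since $\prod_ic_{n_i}\le A_*^qc_n$,
\begin{equation}\label{eq:dom}
\text{the joint law of the pieces is at most }A_*^q\,\PP_{n_1}\otimes\dots\otimes\PP_{n_q}.
\end{equation}

The next lemma defines the constant that governs the critical regime.

\begin{lemma}[The intersection constant]\label{lem:alpha}
As $i\to\infty$ and $n-i\to\infty$, the law of $(\omega_{i+j}-\omega_i)_j$ under $\PP_n$ converges, on finite sets of indices $j$, to a law $\pi$ on two-sided infinite self-avoiding walks. Moreover,
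\begin{equation}\label{eq:alpha}
\alpha:=\int\frac{\pi(d\omega)\,\pi(d\omega')}{|\omega\cap\omega'|}\in(0,1].
\end{equation}
If $\omega$ and $\omega'$ are independent with law $\PP_m$, then $|\omega-\omega'|/m^2\to\alpha$ in $L^1$.
\end{lemma}
The proof is in Appendix~\ref{app:alpha}.

\subsection{Scaling regimes}
Let $L\ge3$, $\T=(\Z/L\Z)^d$ and $V=L^d$. Let $c_n^\T$ be the number of $n$-step self-avoiding walks on $\T$ that start at $0$. Lifting walks to $\Z^d$ gives
\begin{equation}\label{eq:lift}
c_n^\T/c_n=\PP_n(\omega\text{ is injective modulo }L).
\end{equation}
An initial segment of a self-avoiding walk is self-avoiding, so
\begin{equation}\label{eq:mono}
c_{n'}^\T z_c^{n'}\le A_*\,c_n^\T z_c^n\qquad(n'\ge n).
\end{equation}
We write $\rho=n/V$ for the density and $\theta=n^2/V=\rho n$. By Lemma~\ref{lem:green}(c),
\begin{equation}\label{eq:dilute}
1-C\theta\le c_n^\T/c_n\le1,
\end{equation}
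which settles the dilute regime.

\subsection{The critical regime: $n\asymp V^{1/2}$}
\begin{theorem}[The scaling window]\label{thm:window}
With $\alpha$ as in \eqref{eq:alpha},
\[
\lim_{L\to\infty}\ \sup_{n\ge0}\ \Bigl|\frac{c_n^\T}{c_n}-\exp\Bigl(-\frac{\alpha n^2}{2V}\Bigr)\Bigr|=0.
\]
\end{theorem}
The proof is in Section~\ref{sec:critical}.

\subsection{The dense regime: $n\gg V^{1/2}$}
Let $c_n^\Lambda$ be the number of $n$-step self-avoiding walks from $0$ that stay in the box $[-L,L]^d$.

\begin{theorem}[Gaussian bounds up to positive density]\label{thm:dense}
There are $c,C,\rho_*>0$, depending only on $d$, such that the following hold for all $L\ge3$.
\begin{enumerate}
\item[(a)] For all $n$, $\ c_n^\T/c_n\le C\exp(-cn^2/V)$.
\item[(b)] For $n\le\rho_*V$, $\ c_n^\T/c_n\ge\exp(-Cn^2/V)$.
\item[(c)] The ratio $c_n^\Lambda/c_n$ satisfies the bound in (a) for all $n$, and the bound in (b) for $L^{d-2}\le n\le\rho_*V$.
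\end{enumerate}
\end{theorem}
The proof is in Section~\ref{sec:dense}. It does not use Theorem~\ref{thm:window}.

\begin{remark}
We expect that $-\log(c_n^\T/c_n)\sim\alpha\theta/2$ whenever $\theta\to\infty$ and $\rho\to0$, but we do not prove that the constants in (a) and (b) can be matched. We also do not treat $d=4$ or the weakly self-avoiding model.
\end{remark}

\section{The critical regime: Proofs}\label{sec:critical}

\subsection{Regularization by independent shifts}
Fix an integer $k\ge2$. Let $\omega$ have law $\PP_n$, and put $m=\lfloor n/(k+1)\rfloor$. Given $s\ge1$, let $\xi_{a,i}$, for $a\le k$ and $i\le d$, be independent of each other and of $\omega$, with $\PP(\xi_{a,i}=j)$ proportional to $e^{-j/s}$ for $j\ge0$. Define
\begin{equation}\label{eq:pieces}
\sigma_a=(a-1)m+\sum_{a'\le a}\sum_{i\le d}\xi_{a',i},\qquad
\gamma^a=(\omega_{\sigma_a+1},\dots,\omega_{\sigma_a+m}).
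\end{equation}
Thus $\gamma^1,\dots,\gamma^k$ are pieces of $\omega$, in their actual positions, separated by random gaps. We always have $s/n\to0$. The event $\sigma_k+m>n$ then has vanishing probability; on it, we define the pieces with all $\xi_{a,i}$ replaced by $0$. At most $m+k+1$ points of $\omega$ lie outside the pieces.

\begin{lemma}[Independent shifts]\label{lem:shift}
Fix $k$, and let $n,s\to\infty$ with $s/n\to0$. Let $(u_1,\dots,u_k)$ be random elements of $\Z^d$, independent of $(\omega,\xi)$, with $|u_a|/\sqrt s\to0$ in probability. Then the total variation distance between the laws of $(\gamma^a)_{a\le k}$ and $(\gamma^a+u_a)_{a\le k}$ tends to $0$.
\end{lemma}
The proof is in Appendix~\ref{app:shift}.

\subsection{The mean-field chain and its generator}
Let $L\to\infty$ with $n/\sqrt V\to t\in(0,\infty)$, and fix $k$. Take $s=L^{9/4}$, so that $L^2\ll s\ll n$. Let the $u_a$ be independent and uniform on $\{0,\dots,L-1\}^d$. Then Lemma~\ref{lem:shift} applies.

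We place the shifted pieces on the torus one at a time. Let $Z_a$ be the indicator that $\gamma^1+u_1,\dots,\gamma^a+u_a$ are pairwise disjoint modulo $L$, with $Z_0=1$. Write $|Y|_\T$ for the cardinality of the projection of $Y$ to $\T$. Given the pieces and $u_1,\dots,u_{a-1}$, the $a$th shifted piece meets an earlier one with probability
\[
h_a=\frac1V\Bigl|\bigcup_{a'<a}(\gamma^{a'}+u_{a'}-\gamma^a)\Bigr|_\T .
\]
Put $\Delta=m^2/V$.

\begin{lemma}[Generator comparison]\label{lem:gen}
For $1\le a\le k$, we have $\E|h_a-\alpha(a-1)\Delta|\le Ck^2\Delta^2+o(1)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
For $a'<a$, put $p_{a'}=|\gamma^{a'}-\gamma^a|_\T/V\le\Delta$. Given the pieces, the sets in the union are independent uniform translates. The intersection of two of them therefore has mean density $p_{a'}p_{a''}\le\Delta^2$. Bonferroni's inequalities give
\[
\E\Bigl|h_a-\sum_{a'<a}p_{a'}\Bigr|\le k^2\Delta^2 .
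\]
By \eqref{eq:dom}, the joint law of the shapes of $\gamma^a$ and $\gamma^{a'}$ is at most $A_*^5$ times that of two independent walks. Lemma~\ref{lem:alpha} then gives $|\gamma^{a'}-\gamma^a|/m^2\to\alpha$ in $L^1$.

The number of points lost in projecting $\gamma^{a'}-\gamma^a$ to $\T$ is at most the number of quadruples $(i,i',j,j')$ with
\[
(\gamma^{a'}_i-\gamma^{a'}_{i'})-(\gamma^a_j-\gamma^a_{j'})\in L\Z^d\setminus\{0\}.
\]
By \eqref{eq:dom} and Lemma~\ref{lem:green}, its expectation is at most $Cm^2\sum_{u\ne0}(g_m*g_m)(Lu)\le Cm^4/V$. Hence $\E|p_{a'}-\alpha\Delta|\le C\Delta^2+o(1)$, and we sum over $a'$.
\end{proof}

\subsection{Proof of the window approximation}
\begin{proof}[Proof of Theorem~\ref{thm:window}]
It suffices to consider sequences with $n/\sqrt V\to t\in[0,\infty]$. The case $t=0$ follows from \eqref{eq:dilute}, and the case $t=\infty$ from Theorem~\ref{thm:dense}(a). Let $0<t<\infty$. Then $\Delta\to t^2/(k+1)^2$.

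If $\omega$ is injective modulo $L$, then the pieces are pairwise disjoint modulo $L$. If the pieces are disjoint but $\omega$ is not injective, then $\omega_i\equiv\omega_j$ for some $i\ne j$ such that either $|i-j|\le m$ or $i$ lies outside the pieces. By Lemma~\ref{lem:green}(c), this has probability at most $Cn(m+k)/V$. Together with \eqref{eq:lift} and Lemma~\ref{lem:shift}, this gives
\begin{equation}\label{eq:reduce}
|c_n^\T/c_n-\E Z_k|\le Ct^2/k+o(1).
\end{equation}

The limiting process moves at unit speed and is killed at rate $\alpha x$ at position $x$. Its backward equation is $v'(x)-\alpha xv(x)=0$. Put $x_a=a\sqrt\Delta$, and take the solution with $v(x_k)=1$, namely $v(x)=\exp(-\alpha(x_k^2-x^2)/2)$. We have $0<v\le1$ on $[0,x_k]$ and
\[
\frac{v(x_{a-1})}{v(x_a)}=e^{-\alpha(a-1/2)\Delta}=1-\alpha(a-1)\Delta+O(\Delta+k^2\Delta^2).
\]
Telescoping along the chain gives
\[
\E Z_k-v(0)=\sum_{a=1}^k\E\Bigl[Z_{a-1}\bigl((1-h_a)v(x_a)-v(x_{a-1})\bigr)\Bigr].
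\]
By Lemma~\ref{lem:gen}, the right side is at most $Ck(\Delta+k^2\Delta^2)+o(1)\le C(t^2+t^4)/k+o(1)$ in absolute value. Also, $v(0)\to\exp(-\alpha t^2k^2/(2(k+1)^2))$. We combine this with \eqref{eq:reduce}, and let $L\to\infty$ and then $k\to\infty$.
\end{proof}

\section{The dense regime: Proofs}\label{sec:dense}
Both bounds compare the walk with a chain of independent self-avoiding blocks whose length is of order $1/\rho$. There are of order $\theta$ blocks, and each junction costs a constant factor. For the upper bound we take long blocks, so that the cost of avoidance exceeds the cost of a junction. For the lower bound we take short blocks.

\subsection{The upper bound}
It suffices to treat $\rho\le\rho_0$ and $\theta\ge\theta_0$, for constants of our choice. Indeed, the bound is trivial for $\theta<\theta_0$ and for $n\ge V$. For $\rho_0V<n<V$ it follows from \eqref{eq:mono} and the bound at $\lfloor\rho_0V\rfloor$.

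Put $\varepsilon=(8A_*)^{-2}$. We will choose $H\ge1$ and then an integer $k\ge6$. Constants $c,C$ do not depend on these choices. Set
\[
M=\lfloor k/\rho\rfloor,\qquad K=\lfloor n/M\rfloor,\qquad b=\min\{\lfloor L/2\rfloor,\lfloor M^{2/5}\rfloor\}.
\]
In this subsection, $o(1)$ tends to $0$ as $\rho\to0$ and $\theta\to\infty$ with $H,k$ fixed, uniformly in all other data. Then
\begin{equation}\label{eq:scales}
b^2\rho+b^2/M+M/n+b^{2-d}/\rho=o(1).
\end{equation}
For the last term, note that either $b^{d-2}\ge cM^{6/5}$ and $1/\rho\le M$, or else $b=\lfloor L/2\rfloor$ and $b^{2-d}/\rho\le Cb^2/n\le CM/n$.

Partition $\{0,\dots,L-1\}^d$ into boxes with sides in $[b/3,b]$, and repeat the partition periodically. We call the boxes \emph{cells}. Let $\psi(y)=\jb y^{2-d}\one\{|y|\le b\}$.

Concatenate $K$ independent walks of law $\PP_M$. Let $\Omega_i$ be the set of the $M$ points of the $i$th block after its starting point. We build periodic sets $\emptyset=S_0\subset S_1\subset\cdots$ from these blocks. Let $S=S_{i-1}$, $\Omega=\Omega_i$ and $\Omega^{\rm per}=\Omega+L\Z^d$. A cell $Q$ is \emph{full} if $|S\cap Q|\ge\rho|Q|/32$. A point $w\in\Omega$, lying in a cell $Q$, is \emph{regular} if
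\begin{equation}\label{eq:regular}
|\Omega^{\rm per}\cap Q|\le\rho|Q|/32\qquad\text{and}\qquad\sum_{v\in S\cup\Omega^{\rm per}}\psi(w-v)\le H .
\end{equation}
We \emph{mark} the regular points that do not lie in full cells. The set $S_i$ consists of $S_{i-1}$ and all periodic images of the marked points.

Every $S=S_i$ satisfies, for all cells $Q$ and all cubes $D$ of side $b$,
\begin{equation}\label{eq:inv}
|S\cap Q|\le\rho|Q|/16,\qquad\sum_{v\in S\cap D}\sum_{v'\in S}\psi(v-v')\le CH\rho b^d .
\end{equation}
The first bound holds by construction. For the second, charge each pair to a point of the pair that was marked last. That point lies within distance $b$ of $D$, and we apply \eqref{eq:regular} to it.

\begin{lemma}[One block]\label{lem:block}
We can choose $H,k,\rho_0,\theta_0$ so that the following holds. Let $S$ be a periodic set satisfying \eqref{eq:inv}, let $x\in\Z^d$, and let $\Omega=\{x+\omega_j:1\le j\le M\}$ with $\omega\sim\PP_M$. Then
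\[
\PP(\Omega\cap S=\emptyset\text{ and fewer than }M/4\text{ points are marked})\le4\varepsilon .
\]
\end{lemma}

\begin{proof}
If fewer than $M/4$ points are marked, then more than $M/4$ points are irregular, or more than $M/2$ points lie in full cells. We treat the two cases in turn.

\emph{Irregular points.} By Lemma~\ref{lem:green}(b), $\sum_ug_M(y+Lu)\le\jb y^{2-d}+CM/V$ for $|y|\le b$. Fix $j$ and put $w=x+\omega_j$. By Lemma~\ref{lem:green}(c) and \eqref{eq:scales}, the expected number of points of $\Omega^{\rm per}$ within distance $b$ of $w$ is at most
\[
C(b^2+b^dM/V)=o(1)\,\rho b^d .
\]
In the same way, $\E\sum_{v\in\Omega^{\rm per}}\psi(w-v)\le C(1+b^2M/V)\le C$.

It remains to control the contribution of $S$ to \eqref{eq:regular}. The expected number of $j$ with $|\omega_j|\le3b$ is at most $Cb^2=o(M)$. For the other indices, Lemma~\ref{lem:green}(b,c) and \eqref{eq:inv} give
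\[
\E\sum_{j:\,|\omega_j|>3b}\ \sum_{v\in S}\psi(x+\omega_j-v)\le Cb^2\sum_{v\in S,\ |v-x|>2b}g_{4M}(v-x)\le Cb^2\rho M=o(M).
\]
By Markov's inequality, the expected number of irregular points is at most $(C/H+o(1))M$. We fix $H$ so large that more than $M/4$ points are irregular with probability at most $\varepsilon/2+o(1)$.

\emph{Points in full cells.} Form the pieces \eqref{eq:pieces} of $\omega$, with $n$ replaced by $M$ and $s=M^{9/10}$. Here $\rho m\le1$. Let the $u_a$ be independent with law $\varphi(y)$ proportional to $e^{-|y|/b}$. Since $b^2/s\le M^{-1/10}$, Lemma~\ref{lem:shift} applies. Let $N_a$ and $F_a$ be the numbers of points of $x+\gamma^a+u_a$ that lie in $S$ and in full cells, respectively. At most $m+k\le M/6$ points of $\Omega$ lie outside the pieces, once $M$ is large. So the probability that $\Omega$ avoids $S$ and has more than $M/2$ points in full cells is at most
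\begin{equation}\label{eq:shifted}
\PP\Bigl(N_1=\dots=N_k=0,\ \sum_aF_a\ge M/3\Bigr)+o(1).
\end{equation}

Write $\E_u$ for the expectation over the shifts alone. Every translate of $\varphi$ varies by a bounded factor on each cell. By the definition of a full cell, there is therefore $c_1=c_1(d)\in(0,1]$ such that
\begin{equation}\label{eq:first}
\E_uN_a\ge c_1\rho\,\E_uF_a .
\end{equation}
Next let $q_a=\E_uN_a^2$. With $j,j'$ ranging over the times of $\gamma^a$,
\[
q_a\le2\sum_{j\le j'}\ \sum_{v\in S}\varphi(v-x-\omega_j)\,\one\{v+\omega_{j'}-\omega_j\in S\}.
\]
Apply \eqref{eq:dom} with cuts at $j$ and $j'$, and then Lemma~\ref{lem:green}(c). This gives
\[
\E q_a\le Cm\sup_w\sum_{v\in S}\varphi(v-w)\sum_{v'\in S}g_m(v-v')\le Cm\rho\,(H+\rho m)\le CH .
\]
In the second step, we summed over cubes of side $b$, using \eqref{eq:inv} for $|v-v'|\le b$ and Lemma~\ref{lem:green}(b) for $|v-v'|>b$. Hence $\sum_aq_a\le q_*k$ outside an event of probability $\varepsilon$, where $q_*=CH/\varepsilon\ge1$.

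Put $R_*=12q_*/c_1$ and $\lambda=c_1/R_*$. Since $\lambda\rho F_a\le1$,
\[
\one\{N_a=0\}\,e^{\lambda\rho F_a}\le(1-N_a/R_*)^2+2\lambda\rho F_a .
\]
By \eqref{eq:first}, the $\E_u$-expectation of the right side is at most $1+q_a/R_*^2$. The shifts are independent and $\rho M\ge k/2$. So, when $\sum_aq_a\le q_*k$, the conditional probability of the event in \eqref{eq:shifted} is at most
\[
\exp\Bigl(\frac{q_*k}{R_*^2}-\frac{\lambda\rho M}{3}\Bigr)\le\exp\Bigl(-\frac{c_1k}{12R_*}\Bigr).
\]
As $R_*$ does not depend on $k$, we can fix $k$ so that this is at most $\varepsilon$. The two cases together have probability at most $5\varepsilon/2+o(1)$. We finally choose $\rho_0$ small and $\theta_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}(a)]
Suppose that the chain is injective modulo $L$. Then each $\Omega_i$ avoids $S_{i-1}$, and all marked points are distinct modulo $L$. By \eqref{eq:inv}, there are at most $n/16$ marked points. Hence at most $n/(4M)\le K/2$ blocks have $M/4$ or more marked points. At least $K/2$ blocks therefore realize the event of Lemma~\ref{lem:block}.

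We condition successively on the blocks and take a union bound over sets of indices. The chain is injective with probability at most $2^K(4\varepsilon)^{K/2}=(2A_*)^{-K}$. By \eqref{eq:dom} and \eqref{eq:lift},
\[
c_n^\T/c_n\le A_*^{K+1}(2A_*)^{-K}=A_*2^{-K}.
\]
Since $K\ge\theta/k-1$, this proves the bound.
\end{proof}

\subsection{The lower bound}
By \eqref{eq:dilute}, the bound holds for $\theta\le\theta_1$, where $\theta_1\in(0,1]$ is a small constant. Let $\theta\ge\theta_1$. For a constant $\tau\le\theta_1$ to be chosen, put
\[
m=\lfloor\tau/\rho\rfloor,\qquad\ell=\lceil\sqrt m\,\rceil,\qquad K=\lceil2n/m\rceil .
\]
Then $m\le n$ and $m^2/V\le\tau$. In this subsection, $o(1)$ tends to $0$ as $m\to\infty$, which we arrange by taking $\rho_*$ small after $\tau$ is fixed.

Concatenate $K$ independent blocks. Each has a uniform length in $\{m+1,\dots,2m\}$ and is uniform given its length. Let $\Omega_i$ be the range of block $i$, and let $x_i$ be its starting point, with $x_1=0$. The \emph{head} and the \emph{tail} of a block are its first and its last $\lfloor m/4\rfloor+1$ points. The set that block $i$ has to avoid is
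\[
O_i=\bigcup_{j\le i-2}(\Omega_j+L\Z^d)\ \cup\ \bigcup_{u\ne0}(\Omega_{i-1}+Lu)\ \cup\ (\Omega_{i-1}\setminus\text{its tail}),
\]
with $O_1=\emptyset$. Put $U_i=\sum_{v\in O_i}g_{2m}(v-x_i)$.

To spread the blocks evenly, we steer them along fixed targets $y_0=0,y_1,\dots,y_K$. If $\ell\ge L$, take all $y_i=0$. Otherwise, partition $\{0,\dots,L-1\}^d$ into a grid of boxes with sides in $[\ell/3,\ell]$. Go back and forth along a Hamiltonian path of this grid that starts at the box containing $0$, and let $y_i$ be the lowest corner of the box reached after $i$ moves. Then $|y_i-y_{i-1}|\le\ell$, and each box is used at most $C(K\ell^d/V+1)$ times.

For constants $R$ and $\delta\in(0,1)$, we call block $i$ \emph{good} if:
\begin{enumerate}
\item[(G1)] it stays within distance $R\ell$ of $y_i$ and ends within distance $\ell$ of $y_i$;
\item[(G2)] it is injective modulo $L$, it avoids $O_i$, and only its head can meet the tail of block $i-1$;
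\item[(G3)] $U_{i+1}\le\delta$.
\end{enumerate}

\begin{lemma}[Continuation]\label{lem:good}
There are $p,R,\delta,\tau,\rho_*>0$, depending only on $d$, with the following property. Given any good blocks $1,\dots,i-1$, block $i$ is good with probability at least $p$.
\end{lemma}

\begin{proof}
We have $|x_i-y_i|\le2\ell$. By Proposition~\ref{prop:known}(ii), there are $p$ and $R$ such that (G1) has probability at least $2p$ for all large $m$. We fix them.

By (G1) for the earlier blocks and the choice of targets, $O_i$ has at most $D\ell^d$ points in every cube of side $\ell$, where $D=C(Km/V+m\ell^{-d})$. If $\ell\ge L$, this follows simply by counting periods. Since $Km\le3n$ and $d\ge5$,
\begin{equation}\label{eq:D}
Dm\le C\tau+o(1).
\end{equation}

For $j>m/4$ and every $j'\le m/4$, we have $c_j\le c_{j'}*c_{j-j'}$ as functions on $\Z^d$. Averaging over $j'$ and using Lemma~\ref{lem:green}(a,c), we obtain
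\begin{equation}\label{eq:late}
\sum_{m/4<j\le2m}c_j(y)z_c^j\le\frac Cm(g_{2m}*g_{2m})(y)\le f(y),\qquad f(y):=\frac Cm\jb y^2g_{2m}(y).
\end{equation}
Any set $Y$ of at most $m$ points satisfies
\begin{equation}\label{eq:sparse}
\sum_{y\in Y}f(y)\le\frac Cm\sum_{y\in Y}\jb y^{4-d}\le Cm^{4/d-1}=o(1).
\end{equation}

Consider (G2). By Lemma~\ref{lem:green}(c), the block fails to be injective with probability at most $Cm^2/V\le C\tau$, and it meets $O_i$ with probability at most $CU_i\le C\delta$. By \eqref{eq:late} and \eqref{eq:sparse}, it meets the previous tail after time $m/4$ with probability $o(1)$.

Consider (G3). The length of the block is uniform, so $\PP(x_{i+1}-x_i=y)\le Cg_{2m}(y)/m$. Hence $\E g_{2m}(v-x_{i+1})\le Cf(v-x_i)$ for every fixed $v$. Let $\zeta\in(0,1)$, and split $O_i$ according to whether $|v-x_i|$ is at most $\zeta\ell$, lies in $(\zeta\ell,\ell]$, or exceeds $\ell$. We use $U_i\le\delta$ in the first range, the density bound in the second, and $f\le Cg_{8m}$ with Lemma~\ref{lem:green}(b) in the third. For large $m$, this gives
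\[
\sum_{v\in O_i}f(v-x_i)\le C\zeta^2\delta+C\zeta^{4-d}Dm+CDm .
\]
The rest of $O_{i+1}$ has three parts. The tail of block $i-1$ contributes $o(1)$ to $\E U_{i+1}$, by \eqref{eq:sparse}. Block $i$ without its tail contributes at most $C\beta_{\lfloor m/4\rfloor}=o(1)$, by Lemma~\ref{lem:green}(c,d). The nonzero periodic images of block $i$ contribute at most $C\sum_{u\ne0}(g_{2m}*g_{2m})(Lu)\le Cm^2/V\le C\tau$.

By \eqref{eq:D} and Markov's inequality, (G2) or (G3) fails with probability at most
\[
C\delta+C\zeta^2+C\zeta^{4-d}\tau/\delta+o(1).
\]
This is at most $p$ if we choose $\delta$ and $\zeta$ small, then $\tau$ small, and then $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}(b)]
All $K$ blocks are good with probability at least $p^K$. Consider such a chain. For $i<K$, let $w_i$ be the first point of block $i$ that also lies on block $i+1$. By (G2), $w_i$ is in the tail of block $i$ and in the head of block $i+1$. Erase the part of block $i$ after $w_i$ and the part of block $i+1$ before $w_i$. By (G2) and the choice of $w_i$, the resulting walk is injective modulo $L$. Its length $n'$ satisfies $n\le Km/2\le n'\le2Km$.

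The chain can be recovered from this walk, the retained lengths of the first $K-1$ blocks, and the erased parts. There are at most $(2m)^{K-1}$ choices for the lengths. At junction $i$, the erased part is a pair of self-avoiding walks between $w_i$ and $x_{i+1}$. With weight $z_c$ per step, such pairs have total weight at most $B=\sum_yG_{z_c}(y)^2<\infty$. A given chain with $N$ steps in total has probability at most $m^{-K}z_c^N$. Therefore, by \eqref{eq:mono},
\begin{equation}\label{eq:count}
p^K\le m^{-K}(2mB)^{K-1}\sum_{n'=n}^{2Km}c_{n'}^\T z_c^{n'}\le2KA_*(2B)^{K-1}\,c_n^\T z_c^n .
\end{equation}
Thus $c_n^\T/c_n\ge e^{-CK}$. Since $K\le5\theta/\tau$, the proof is complete.
\end{proof}

\subsection{Walks in a box}
\begin{proof}[Proof of Theorem~\ref{thm:dense}(c)]
A self-avoiding walk in $[-L,L]^d$ is injective modulo $2L+1$, so the upper bound follows from (a).

For the lower bound, run the preceding construction on the torus of side $L'=\lfloor L/(R+1)\rfloor$, after decreasing $\rho_*$ by a constant factor. The range of $n$ is empty unless $L$ is large. Since $n\ge L^{d-2}$, we have $n^2/L'^d\ge1$ and $m\le L'^d/n\le L'^2$, so $\ell\le L'$. By (G1), every good chain stays within distance $L'+R\ell\le L$ of the origin. The inequality \eqref{eq:mono} also holds for $c_n^\Lambda$. Hence \eqref{eq:count} holds with $c_n^\Lambda$ in place of $c_n^\T$.
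\end{proof}

\section{Applications}\label{sec:app}
Let $\chi^\T(z)=\sum_nc_n^\T z^n$ be the susceptibility of the torus. Under the law that gives each walk the probability $z^{|\omega|}/\chi^\T(z)$, let $\mathcal L$ denote the length. We define $\chi^\Lambda$ and the length in the box in the same way.

\subsection{The universal profile}
\begin{corollary}\label{cor:profile}
Fix $w\in\mathbb R$ and let $z=z_ce^{w/\sqrt V}$. As $L\to\infty$,
\[
\frac{\chi^\T(z)}{\sqrt V}\longrightarrow A\int_0^\infty e^{wt-\alpha t^2/2}\,dt .
\]
Moreover, $\mathcal L/\sqrt V$ converges in law, with all moments, to the density on $(0,\infty)$ proportional to $e^{wt-\alpha t^2/2}$. In particular, at $z=z_c$,
\[
\chi^\T(z_c)\sim A\sqrt{\frac{\pi V}{2\alpha}},\qquad\E\mathcal L\sim\sqrt{\frac{2V}{\pi\alpha}} .
\]
\end{corollary}

\begin{proof}
Let $t>0$ and $n=\lfloor t\sqrt V\rfloor$. Theorem~\ref{thm:window} and Proposition~\ref{prop:known}(i) give $c_n^\T z^n\to Ae^{wt-\alpha t^2/2}$. By Theorem~\ref{thm:dense}(a), $c_n^\T z^n\le Ce^{|w|t-ct^2}$. Now apply dominated convergence.
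\end{proof}

The substitution $t=x^2/\sqrt{2\alpha}$ turns the limit into a multiple of $\int_0^\infty xe^{-x^4/4+w'x^2/2}\,dx$, with $w'=w\sqrt{2/\alpha}$. This is the zero-component profile conjectured in~\cite{MPS}.

\subsection{Exponents of the supercritical walk}
\begin{corollary}\label{cor:super}
There are $c,C,\varepsilon_0>0$, depending only on $d$, such that the following hold for $z=z_ce^\varepsilon$.
\begin{enumerate}
\item[(a)] On the torus, for all large $L$ and uniformly in $0\le\varepsilon\le\varepsilon_0$,
\[
ce^{c\varepsilon^2V}\le\frac{\chi^\T(z)}{\sqrt V}\le Ce^{C\varepsilon^2V},\qquad c\le\frac{\E\mathcal L}{\sqrt V+\varepsilon V}\le C .
\]
\item[(b)] In the box, for each fixed $\varepsilon\in(0,\varepsilon_0]$ and all large $L$,
\[
c\varepsilon^2\le V^{-1}\log\chi^\Lambda(z)\le C\varepsilon^2,\qquad c\varepsilon\le V^{-1}\E\mathcal L\le C\varepsilon .
\]
\end{enumerate}
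\end{corollary}

\begin{proof}
Summing Theorem~\ref{thm:dense}(a) over $n$ gives the upper bound on $\chi^\T$, for every $\varepsilon\ge0$. Let $C_1$ be the constant in Theorem~\ref{thm:dense}(b), and put $n_1=\varepsilon V/(2C_1)$. For $n_1\le n\le n_1+\sqrt V$, we have $\varepsilon n-C_1n^2/V\ge\varepsilon^2V/(4C_1)-C_1$. These $n$ are at most $\rho_*V$ if $\varepsilon_0$ is small and $L$ is large. This gives the lower bound on $\chi^\T$.

The function $\Phi(\varepsilon)=\log(\chi^\T(z_ce^\varepsilon)/\sqrt V)$ is convex, and $\Phi'=\E\mathcal L$. With $\varepsilon'=\varepsilon+V^{-1/2}$,
\[
\Phi'(\varepsilon)\le\frac{\Phi(\varepsilon+\varepsilon')-\Phi(\varepsilon)}{\varepsilon'}\le C\varepsilon'V .
\]
Convexity also gives $\Phi'(\varepsilon)\ge(\Phi(\varepsilon)-\Phi(0))/\varepsilon\ge c\varepsilon V-C/\varepsilon$ for $\varepsilon>0$, and $\Phi'(\varepsilon)\ge\Phi'(0)\ge c\sqrt V$ by Corollary~\ref{cor:profile}. This proves (a).

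For fixed $\varepsilon>0$ and large $L$, we have $n_1\ge L^{d-2}$. Part (b) therefore follows from Theorem~\ref{thm:dense}(c) by the same argument, using $0\le\log\chi^\Lambda(z_c)\le C\log V$.
\end{proof}

\appendix

\section{Regularization results}\label{app:reg}

\subsection{Expansion at finitely many junctions}
For a nearest-neighbour walk $\omega$ of length $n$ and an integer $0<t<n$,
\begin{equation}\label{eq:KJK}
\one\{\omega\text{ self-avoiding}\}=\sum_{i,j}\one\{\omega[0,i]\text{ self-avoiding}\}\,J(\omega[i,j])\,\one\{\omega[j,n]\text{ self-avoiding}\}.
\end{equation}
The sum is over $i<t<j$ and the single pair $i=j=t$. This is \cite[Lemma~5.2.5]{MS}. It is obtained by expanding $\prod_{s<s'}(1-\one\{\omega_s=\omega_{s'}\})$ over sets of pairs, and taking $(i,j)$ to be the component containing $t$ of the union of the intervals $(s,s')$.

Fix $r\ge1$ and cut times $0<t_1<\dots<t_q<n$, at distance more than $2r$ from each other and from $0$ and $n$. A \emph{junction datum} $\eta$ specifies, for each cut $t_l$, an interval as in \eqref{eq:KJK} of length at most $r$, located relative to $t_l$, and a walk $\eta_l$ of that length. Let $n_0,\dots,n_q$ be the lengths of the complementary intervals. Let $\PP^\eta$ be the law of the concatenation of the $\eta_l$ with independent walks of laws $\PP_{n_0},\dots,\PP_{n_q}$. Put
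\begin{equation}\label{eq:weights}
W(\eta)=\frac1{c_nz_c^n}\prod_{l=1}^qJ(\eta_l)z_c^{|\eta_l|}\prod_{l=0}^qc_{n_l}z_c^{n_l}.
\end{equation}

\begin{lemma}\label{lem:junction}
There are $e_r\to0$ and constants $C_q$, independent of $r$, $n$ and the cuts, such that $\sum_\eta|W(\eta)|\le C_q$ and
\[
\Bigl\|\PP_n-\sum_\eta W(\eta)\PP^\eta\Bigr\|_{\rm TV}\le C_qe_r .
\]
\end{lemma}

\begin{proof}
Let $e_r$ be the part of the sum in Proposition~\ref{prop:known}(iv) with $|\eta|>r$. Multiply \eqref{eq:KJK} at $t_1$ by $z_c^n$. An interval of length $j\ge2$ has $j-1$ possible locations. So the terms with $j>r$ have total variation at most $A_*^2e_r$, and the other terms have total variation at most $C$. In each of the latter, the last factor is the indicator of a self-avoiding walk on an interval that contains $t_2,\dots,t_q$ in its interior. We repeat the expansion on that factor, and finally divide by $c_nz_c^n\ge1$.
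\end{proof}

\subsection{Proof of Lemma~\ref{lem:alpha}}\label{app:alpha}
Seen from time $i$, the reversed past and the future of $\omega$ are independent walks of laws $\PP_i$ and $\PP_{n-i}$, conditioned to meet only at the origin. This event has probability $c_n/(c_ic_{n-i})\ge A_*^{-2}$. By Lemma~\ref{lem:green}(c,d), the two independent walks meet at a pair of times, one of which exceeds $r$, with probability at most $C\beta_r$. The conditioning is therefore uniformly approximated by a condition on the first $r$ steps. The existence of $\pi$ now follows from Proposition~\ref{prop:known}(ii).

Next we prove a law of large numbers. Let $f$ be a function of finitely many increments around time $0$, and let $f_i$ be its value around time $i$. Let $i$, $j-i$ and $n-j$ tend to infinity, and apply Lemma~\ref{lem:junction} with one cut halfway between $i$ and $j$. Under each $\PP^\eta$, the variables $f_i$ and $f_j$ are eventually independent, and their means tend to $\pi(f)$. Also, $|\sum_\eta W(\eta)-1|\le Ce_r$. Letting $r\to\infty$ afterwards, we get $\E[f_if_j]\to\pi(f)^2$. Hence $n^{-1}\sum_if_i\to\pi(f)$ in $L^2$.

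Now let $\omega,\omega'$ be independent with law $\PP_m$. The point $\omega_i-\omega'_j$ has exactly
\[
\nu_{ij}=\#\{(i',j'):\omega_{i'}-\omega_i=\omega'_{j'}-\omega'_j\}
\]
representations as a difference. Thus $|\omega-\omega'|=\sum_{i,j}1/\nu_{ij}$. Let $\nu^r_{ij}$ count only the pairs with $|i'-i|\le r$ and $|j'-j|\le r$. By Lemma~\ref{lem:green}(c,d), $\E\nu_{ij}\le C$ and $\E(\nu_{ij}-\nu_{ij}^r)\le C\beta_r$.

Up to an error $O(r/m)$, the average $m^{-2}\sum_{i,j}1/\nu^r_{ij}$ is a bilinear function of the frequencies of $2r$-step patterns in the two walks. By the law of large numbers, it converges in $L^1$ to the $\pi\otimes\pi$-mean of $1/|\omega[-r,r]\cap\omega'[-r,r]|$. This mean decreases to $\alpha$ as $r\to\infty$, which proves the convergence. Finally, the bound $\E\nu_{ij}\le C$ passes to the limit, so Jensen's inequality gives $\alpha\ge1/C$. \qed

\subsection{Proof of Lemma~\ref{lem:shift}}\label{app:shift}
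Put $z=z_ce^{-1/s}$ and $\chi=\sum_xG_z(x)$, so that $cs\le\chi\le Cs$. Let $\kappa$ be the $d$-fold convolution of the probability law $G_z/\chi$. We first show that
\begin{equation}\label{eq:smooth}
\|\kappa-\kappa(\cdot+e)\|_1\to0\qquad\text{whenever }|e|/\sqrt s\to0 .
\end{equation}
By Proposition~\ref{prop:known}(iii), $|\widehat\kappa(p)|\le\min\{1,C/(s|p|^2)\}^d$. Parseval's identity gives
\[
\|\kappa-\kappa(\cdot+e)\|_2^2\le C|e|^2\int|p|^2|\widehat\kappa(p)|^2\,dp\le C|e|^2s^{-1-d/2}.
\]
By Proposition~\ref{prop:known}(v) and Lemma~\ref{lem:green}(a), the first moment of $\kappa$ is at most $C\sqrt s$. We apply the Cauchy--Schwarz inequality on $\{|x|\le R\sqrt s\}$ and Markov's inequality outside it. For $R\ge2$ and $|e|\le\sqrt s$, the norm in \eqref{eq:smooth} is then at most $CR^{d/2}|e|/\sqrt s+C/R$. This proves \eqref{eq:smooth}.

The positioned pieces are determined by their increments and by the $k$ displacements across the gaps,
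\[
X_1=\omega_{\sigma_1},\qquad X_a=\omega_{\sigma_a}-\omega_{\sigma_{a-1}+m}\quad(a\ge2).
\]
Here the increments of the $a$th piece are those of $\omega$ on $[\sigma_a,\sigma_a+m]$. Adding the shifts leaves the increments unchanged and replaces $X_a$ by $X_a+u_a-u_{a-1}$, where $u_0=0$.

Fix $r$. With probability $1-o(1)$, all $\xi_{a,i}$ exceed $2r$ and their sum is at most $m/2$. On this event, apply Lemma~\ref{lem:junction} conditionally on $\xi$, with $q=k(d+1)$ cuts. We cut at the right endpoint of each of the $kd$ intervals of lengths $\xi_{a,i}$ that make up the gaps, and at each time $\sigma_a+m$.

The finite set of junction data does not depend on $\xi$. Fix one datum $\eta$. The independent walks inside the $k$ pieces have lengths that do not depend on $\xi$. The final walk has length at least $m/2-r$, so its factor in \eqref{eq:weights} is $A+o(1)$, uniformly in $\xi$. The independent walk inside the interval of length $\xi_{a,i}$ has length $\xi_{a,i}-j$, where $j\le2r$ is determined by $\eta$. We include its factor from \eqref{eq:weights} and average over $\xi_{a,i}$. Its displacement then has the measure
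\[
x\longmapsto\sum_{l\ge j}(1-e^{-1/s})e^{-l/s}z_c^{l-j}c_{l-j}(x)=(1-e^{-1/s})e^{-j/s}G_z(x),
\]
which is a bounded multiple of $G_z/\chi$. Removing the restrictions on $\xi$ costs $o(1)$ in total variation, because all factors in \eqref{eq:weights} are bounded.

Up to $o(1)$, the term indexed by $\eta$ is therefore a bounded multiple of a product law. Under this law, $X_1,\dots,X_k$ are independent of each other and of the increments of the pieces, and each $X_a$ has the law $\kappa$ translated by a fixed vector. By \eqref{eq:smooth}, adding the shifts changes this term by $o(1)$ in total variation. Adding independent shifts cannot increase the total variation norm of the remainder in Lemma~\ref{lem:junction}. So the upper limit of the distance in Lemma~\ref{lem:shift} is at most $2C_qe_r$. We conclude by letting $r\to\infty$. \qed

\section{Auxiliary lemma}\label{app:aux}

\begin{lemma}[Green function estimates]\label{lem:green}
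Let $N\ge1$.
\begin{enumerate}
\item[(a)] We have $\sum_xg_N(x)\le CN$ and $\sum_x|x|g_N(x)\le CN^{3/2}$. Moreover,
\[
(g_N*g_N)(x)\le C\jb x^2g_N(x)\le CNg_{4N}(x).
\]
\item[(b)] If $Y\subset\Z^d$ has at most $Db^d$ points in every cube of side $b\ge1$, then
\[
\sum_{y\in Y,\ |y-x|>b}g_N(y-x)\le CDN\q\quad\text{for all }x .
\]
In particular, $\sum_{u\ne0}g_N(x+Lu)\le CN/V$ for $|x|\le L/2$.
\item[(c)] We have $\sum_{j\le N}c_j(x)z_c^j\le Cg_N(x)$ and $\PP_n(\omega_j-\omega_i=x)\le A_*^2c_{|j-i|}(x)z_c^{|j-i|}$. Consequently, for each $i$,
\[
\sum_{j:\,|j-i|\le N}\PP_n(\omega_j-\omega_i=x)\le Cg_N(x),\qquad
\sum_{j:\,0<|j-i|\le N}\PP_n(\omega_j\equiv\omega_i)\le\frac{CN}V .
\]
\item[(d)] We have $G_{z_c}(x)\le C\jb x^{2-d}$, and $\beta_r:=\sum_x\jb x^{2-d}\sum_{j>r}c_j(x)z_c^j\to0$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two bounds follow by summing over spheres. For the third, use the triangle inequality in the exponential factors, and $\sum_y\jb y^{2-d}\jb{x-y}^{2-d}\le C\jb x^{4-d}$, which holds for $d\ge5$.

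(b) If $|y-x|>b$ and $|y'-y|\le b/2$, then $g_N(y-x)\le Cg_{4N}(y'-x)$. Average over $y'$ and sum over $y$. Each $y'$ occurs for at most $CDb^d$ points $y$, so (a) gives the bound. For the special case, take $Y=x+L\Z^d$, centre $0$, $b=\lfloor L/3\rfloor$ and $D=b^{-d}$.

(c) For $j\le N$ we have $z_c^j\le e\,(z_ce^{-1/N})^j$, so the first bound follows from Proposition~\ref{prop:known}(v). The second follows by cutting the walk at $i$ and $j$ and using $c_n\ge\mu^n$. For the last, note that $\omega_j\ne\omega_i$, and apply (b).

(d) Let $N\to\infty$ in Proposition~\ref{prop:known}(v). Since $2(d-2)>d$, dominated convergence gives $\beta_r\to0$.
\end{proof}

\end{document}
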